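\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,parskip}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\SZK}{\mathsf{SZK}}
\newcommand{\NISZK}{\mathsf{NISZK}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Min}{\mathrm{Min}}
\newcommand{\bff}{\mathbf f}

\title{Batch verification for statistical zero knowledge: a square-root law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how many bits must be exchanged to prove, in statistical zero knowledge, that $k$ instances of a problem in $\SZK$ are all true. \citet{krrsv} raised the question of whether one can improve on $k$ separate proofs, and the general protocols published since then cover only the non-interactive subclass $\NISZK$. We show that every problem in $\SZK$ has a public-coin, honest-verifier batch proof with communication $k^{1/2+\varepsilon}\poly(n)$, where $n$ is the instance length and $\varepsilon>0$ is any constant. The protocol needs no setup or computational assumption, and it relativizes. We also prove that showing $k$ black-box functions to be two-to-one requires $\Omega(\sqrt k)$ bits, even with private coins. The optimal exponent for relativizing batch verification of $\SZK$ is therefore exactly $1/2$.
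\end{abstract}

\section{Introduction}

This paper concerns batch verification in statistical zero knowledge. Let $\Pi$ be a promise problem and let $z_1,\dots,z_k$ be instances of length $n$. An unbounded prover wants to convince a polynomial-time verifier of the claim
\[
 z_1,\dots,z_k\ \text{are all YES instances of }\Pi,
\]
while revealing nothing else.

\begin{definition}[Batch proof]
A batch proof is an interactive protocol, together with a polynomial-time simulator, with three error parameters. If all instances are YES, the verifier rejects with probability at most the \emph{completeness error}, and the simulator's output is within the \emph{simulation error}, in total variation, of the honest verifier's view. If some instance is NO, no prover is accepted with probability above the \emph{soundness error}. The \emph{communication} is the total number of bits sent in both directions.
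\end{definition}

The case $k=1$, with negligible errors, defines the class $\SZK$ \citep{gmr}. This class contains graph isomorphism, quadratic residuosity and several lattice problems, and it has natural complete problems \citep{sv,gv}. Running a proof once per instance costs $k\cdot\poly(n)$ bits. \citet{krrsv} asked whether every problem in $\SZK$ admits something better.

\subsection{The difficulty of batching in zero knowledge}

Checking a random sample of the instances is unsound, since only one of them may be false. If zero knowledge is dropped, the protocol for $\mathsf{IP}=\mathsf{PSPACE}$ \citep{lfkn,shamir} gives communication $\poly(n,\log k)$, but we do not know how to simulate its messages. A batch proof must depend on every instance while using only short messages that the verifier could have sampled alone.

\subsection{Batch verification for $\NISZK$}

Earlier work treats the subclass $\NISZK$ of problems with non-interactive proofs. For this class, \citet{krrsv} obtained communication $\poly(n)+k\cdot\poly(\log n,\log k)$. \citet{krv} reached a similar bound with public coins and malicious verifiers, and \citet{mnrv} reduced the communication to $\poly(n,\log k)$. \citet{keret} made the prover efficient for problems that also have unique witnesses. Lower bounds for batching have been studied in the different setting of $\mathsf{QMA}$ query and communication complexity \citep{bjk}.

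The general protocols for $\NISZK$ compose circuits, hashing the output of each into the input of the next. Composition can only lose entropy, so it certifies that every circuit has high entropy. A general $\SZK$ instance also involves an upper bound on entropy, at a threshold that the verifier does not know. Indeed, the two classes differ relative to an oracle \citep{lz}. This leaves two questions.
\begin{itemize}
\item Does every problem in $\SZK$ have a batch proof with communication sublinear in $k$?
\item Can the polylogarithmic dependence on $k$ be extended from $\NISZK$ to $\SZK$?
\end{itemize}

\subsection{Our contributions}

We answer the first question positively, and the second negatively for all relativizing methods, with matching exponents.
\begin{itemize}
\item Theorem~\ref{thm:upper} gives a public-coin batch proof with communication $k^{1/2+\varepsilon}\poly(n)$ for all of $\SZK$. The main new step merges about $\sqrt k$ instances into one while keeping the fluctuations of entropy at $k^{\varepsilon}\poly(n)$.
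\item Theorem~\ref{thm:lower} gives an $\Omega(\sqrt k)$ lower bound for the Collision problem, for any number of rounds and with private coins. Hence there is an oracle relative to which the exponent $1/2$ cannot be lowered.
\end{itemize}

\paragraph{Organization of the paper.}
Section~\ref{sec:method} constructs the protocol and Section~\ref{sec:validity} gives its guarantees. Section~\ref{sec:lower} presents the lower bound. The main text explains the arguments, and the appendices contain the full proofs.

\section{Methodology}\label{sec:method}

We begin with notation. Logarithms are in base $2$, $U_a$ is uniform on $\{0,1\}^a$, and $k,n\ge2$. A \emph{sampler} $D$ is a circuit evaluated on a uniform input. Its \emph{width} is the larger of its input and output lengths, and we pad samplers to a common width when needed. We write $D[y]$ for the probability of the output $y$, and $\iota_D(y)=-\log D[y]$. For $y\sim D$, the random variable $\iota_D=\iota_D(y)$ has mean $H(D)$, the Shannon entropy. The product $D\times D'$ runs two samplers independently. Hash functions are drawn from pairwise independent families with keys of linear length, such as affine Toeplitz maps.

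A random variable $X$ is \emph{$(\sigma,K)$-concentrated at $\mu$} if $\E\,2^{|X-\mu|/\sigma}\le K$. Let $\|X\|=\inf\{\sigma>0:\E\,2^{|X|/\sigma}\le2\}$, which is a norm. For $K\ge2$, concentration implies
\begin{equation}\label{eq:conc}
 |\E X-\mu|\le\|X-\mu\|\le\sigma\log K,\qquad \P(|X-\mu|\ge t)\le K2^{-t/\sigma}.
\end{equation}
At a fixed $\sigma$, a sum of independent variables is concentrated at the sum of their centers, and the values of $K$ multiply. A minimum is concentrated at the minimum of the centers, and the values of $K$ add. We call $D$ \emph{$\sigma$-flat} if $\|\iota_D-H(D)\|\le\sigma$. Throughout, $\lambda$ is an error parameter and $C$ is a sufficiently large absolute integer constant.

The \emph{gap} of a pair of samplers $(A,B)$ is $H(B)-H(A)$. In the problem Entropy Difference, YES instances have gap at most $-1$ and NO instances have gap at least $1$. \citet{gv} showed that it is complete for $\SZK$ under polynomial-time many-one reductions, by a proof that relativizes. It therefore suffices to batch this problem.

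\subsection{Taking minima of entropies}

Products add entropies, but they also increase fluctuations. We pair them with a second operation, based on the composition used by \citet{krrsv} and \citet{mnrv}.

\begin{definition}[Chain]
Given samplers $D_1,\dots,D_\nu$, put $D_j^+=D_j\times U_\lambda$ and draw independent hash functions $h_2,\dots,h_\nu$. The chain of $D_1,\dots,D_\nu$ is the sampler
$D_\nu^+\circ h_\nu\circ\cdots\circ D_2^+\circ h_2\circ D_1^+$.
\end{definition}

The self-information of a chain is close to the smallest self-information along it. If we chain many copies of a sampler, each padded with a suitably random number of uniform bits, this minimum is tightly concentrated.

\begin{lemma}\label{lem:min}
Fix integers $r,s\ge1$, and let $\sigma\ge\lambda$ be an integer. Suppose each of $D_1,\dots,D_r$ has width at most $w$ and is a product of a uniform string and at most $s$ samplers that are $\sigma$-flat. One can construct a keyed sampler $F=\Min(D_1,\dots,D_r)$ such that, except with probability $O_{r,s}(2^{-\lambda})$ over the key,
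\[
 F\text{ is $C\sigma$-flat},\qquad \big|H(F)-\min_j H(D_j)\big|\le C(s+\log r)\sigma .
\]
It has width at most $w+C(s+\log r)\sigma$ and makes $O_{r,s}(1)$ calls to the $D_j$ and to hash functions. Its key has $O_{r,s}(w+\sigma)$ bits.
\end{lemma}

The flatness bound does not depend on $s$. We can thus multiply the number of factors by a large constant while multiplying the fluctuations only by $C$. A similar alternation of sums and minima appears in hierarchical models of directed polymers \citep{dg}.

\subsection{Compressing the instances}

Iterating Lemma~\ref{lem:min} reduces $k$ instances to about $\sqrt k$ instances of width about $\sqrt k$. All the resulting samplers have nearly the same entropy, although its value stays unknown.

\begin{proposition}\label{prop:compress}
For each $\varepsilon>0$ there are a constant $c_\varepsilon$ and a randomized algorithm as follows. It receives $k$ instances of Entropy Difference of size $n$ and an even integer $\lambda\ge c_\varepsilon\log(kn)$. In time $\poly(k,n,\lambda)$ it outputs pairs $(A_1,B_1),\dots,(A_L,B_L)$ of width $w$, and integers $\rho,g,\Gamma$. These five parameters depend only on $k,n,\lambda,\varepsilon$, and
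\[
 \lambda\le\rho,\qquad 10\rho^2\lambda\le g\le\Gamma\le k^\varepsilon\poly(n,\lambda),\qquad w,\Gamma\le2^\lambda .
\]
Each of $L$, $w$ and the number of coins is at most $k^{1/2+\varepsilon}\poly(n,\lambda)$. Except with probability $\poly(k,n,\lambda)2^{-\lambda/2}$, each output sampler $D$ has a \emph{level} $\mu(D)\in[0,w]$ such that:
\begin{enumerate}
\item[\rm(P1)] $\|\iota_D-\mu(D)\|\le\rho$ and $|\supp D|\le2^{\mu(D)+\rho}$;
\item[\rm(P2)] all $2L$ levels lie in an interval of length $\Gamma$;
\item[\rm(P3)] if all inputs are YES, then $\mu(B_i)\le\mu(A_i)+g$ for every $i$;
\item[\rm(P4)] if some input is NO, then $\mu(B_i)\ge\mu(A_i)+2g$ for some $i$.
\end{enumerate}
\end{proposition}

\subsection{The protocol}\label{sec:protocol}

The prover repeatedly finds a sample that hashes to a preimage of its previous sample. This game comes from \citet{okamoto} and \citet{gv}. Their moves are as long as the samplers are wide, and we must make almost all moves short.

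\paragraph{(i) A schedule.}
For $i=1,\dots,L$, list a \emph{run} of $\rho\lambda+1$ copies of $B_i$, followed by one copy of $A_i$. Call the whole list $D_0,\dots,D_m$. Put $p=3\rho\lambda$ and define padding lengths
\[
 p_j=\begin{cases}
 p&\text{if $D_{j-1}$ and $D_j$ belong to the same run},\\
 p+g&\text{if step $j$ passes from $B_i$ to $A_i$},\\
 p+\Gamma&\text{if step $j$ passes from $A_i$ to $B_{i+1}$}.
 \end{cases}
\]

\paragraph{(ii) Short challenges.}
Hash functions from at most $w+p+\Gamma$ bits to $w$ bits have keys of length $a=O(w+\Gamma)$. By \citet{guv}, there is a polynomial-time extractor
\[
 \mathrm{Ext}:\{0,1\}^{2a+w+\lambda}\times\{0,1\}^{O(\lambda)}\to\{0,1\}^a
\]
whose output is $2^{-\lambda}$-close to uniform when the first argument has min-entropy at least $2a$ and the second is independent and uniform. Given a master string $W$ and a challenge $\beta_j$, let $h_j$ be the hash function with key $\mathrm{Ext}(W,\beta_j)$.

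\paragraph{(iii) Short replies.}
Within the first run, the \emph{tag} of $y\in\{0,1\}^w$ is $y$ itself. At a later step $j$, the tag is the value at $\alpha_j\in\mathrm{GF}(2^{30\Gamma})$ of the polynomial whose coefficients are the bits of $y$.

\paragraph{Running the protocol.}
\begin{enumerate}
\item The verifier sends the coins for Proposition~\ref{prop:compress} and a uniform $W$.
\item The prover sends a string $y_0\in\{0,1\}^w$.
\item For $j=1,\dots,m$, the verifier sends uniform $(\beta_j,\alpha_j)$ and the prover replies with a tag.
\item The prover sends $x\in\{0,1\}^w$ and $u_j\in\{0,1\}^{p_j}$ for each $j$. The verifier computes
\begin{equation}\label{eq:back}
 y_m=D_m(x),\qquad y_{j-1}=D_{j-1}\big(h_j(y_j,u_j)\big)\quad(j=m,\dots,1).
\end{equation}
It accepts if it recovers the announced $y_0$ and every $y_j$ has its announced tag.
\end{enumerate}
The simulator draws the verifier's messages, $x$ and the $u_j$ uniformly, and obtains $y_0$ and the tags from \eqref{eq:back}. The honest prover draws each message from the simulator's conditional law given the transcript so far, and aborts if that law is undefined.

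\section{Validity of the protocol}\label{sec:validity}

\begin{theorem}\label{thm:upper}
For every $\Pi\in\SZK$ and every constant $\varepsilon>0$, there is a public-coin batch proof for $\Pi$ with all three errors at most $2^{-\kappa}$ and communication
\[
 k^{1/2+\varepsilon}\,\poly(n,\kappa).
\]
The verifier and simulator run in time $\poly(k,n,\kappa)$. The same holds relative to every oracle.
\end{theorem}

The polynomials may depend on $\Pi$ and $\varepsilon$. No relation between $k$ and $n$ is required.

\subsection{A proof sketch of Theorem~\ref{thm:upper}}

Write $\mu_j=\mu(D_j)$, and define the \emph{surplus} of step $j$ as
\[
 d_j=p_j+\mu_j-\mu_{j-1}.
\]
If all instances are YES, every surplus is at least $p$. Then $(y_j,u_j)$ has enough entropy for $y_{j-1}$ to be nearly a fresh sample of $D_{j-1}$, independent of $\beta_j$. Simulated challenges therefore look uniform given the past, which gives both completeness and zero knowledge.

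For soundness, we show that each tag commits the prover to a single string. The prover would like this string to be unusually likely, so that it has many preimages. The tail bound in (P1) removes any such advantage in the course of a run. At the pair given by (P4) the surplus is very negative, and the prover has no string with which to continue.

\section{Optimality of the exponent}\label{sec:lower}

Let $N=2^n$. An instance of Collision is a function $f:[N]\to[N^3]$, given by query access. It is YES if $f$ is two-to-one and NO if $f$ is one-to-one. The pair $(U_{2n-1},f\times f)$ reduces it to Entropy Difference, so Theorem~\ref{thm:upper} applies.

\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ such that the following holds for all sufficiently large $k$, whenever $k,q\le2^{n/30}$. Consider a batch proof for $k$ instances of Collision with completeness and soundness errors at most $1/3$ and simulation error at most $k^{-2}$. If its verifier and simulator make at most $q$ queries each, then its communication is at least $c\sqrt k$.
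\end{theorem}

The theorem allows private coins, any number of rounds, and unbounded computation between queries.

\subsection{Implications for relativizing protocols}

\begin{corollary}\label{cor:oracle}
There are an oracle $O$ and a language in $\SZK^O$ with the following property. For every integer $j\ge1$, every batch proof relative to $O$ for $k=n^j$ instances, with negligible errors, has communication at least $c\sqrt k$ for infinitely many $n$.
\end{corollary}

In particular, no relativizing construction achieves communication $k^{1/2-\varepsilon}\poly(n)$ for all of $\SZK$.

\subsection{A proof sketch of Theorem~\ref{thm:lower}}

A random \emph{paired} function is obtained by drawing a uniform perfect matching of $[N]$ and giving each pair an independent uniform value in $[N^3]$. Let $\bff=(f_1,\dots,f_k)$ consist of independent paired functions. Let $\bff^{(i)}$ be $\bff$ with $f_i$ replaced by a uniformly random function, and let $I$ be uniform on $[k]$. Except with probability $k/N$, $\bff$ is a YES input. Likewise, $\bff^{(I)}$ is a NO input except with probability $k/N$.

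We first show that pairing gives almost no help in finding a short certificate that contains no collision. This holds however many candidate certificates there are.

\begin{lemma}\label{lem:split}
Assign nonnegative weights to a collection of injective partial functions from $[N]$ to $[N^3]$, each defined on at most $d$ points, where $n\ge2$. Let $G(f)$ be the largest weight of a member that $f$ extends, or zero if there is none. Then
\[
 \E\,G(f_{\mathrm{uniform}})\ge\big(1-3d^2/\sqrt N\big)\,\E\,G(f_{\mathrm{paired}}).
\]
\end{lemma}

The proof ties one pair at a time, in the manner of \citet{bk}. Each step costs a product of two small probabilities, where a direct estimate gives their sum. \citet[Lemma~2]{chb} use a product estimate of this kind to control transpositions in permutation tests. Here it keeps the total error small over nearly $N/2$ steps.

Certificates of this type can witness lower bounds on the output probabilities of an algorithm. This leads to our main estimate.

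\begin{lemma}\label{lem:stable}
Let $k,q$ be as in Theorem~\ref{thm:lower} and let $\log k\le S\le k$. Suppose a randomized $q$-query algorithm outputs $(\pi,b)\in\mathcal T\times\{0,1\}$, where $|\mathcal T|\le2^S$, and each output has probability $P^{\bff}(\pi,b)\ge2^{-2S-1}$ under every oracle. Let $\varphi:[0,1]^2\to[0,\infty)$ be nondecreasing in each argument, with $\varphi(0,0)=0$ and
\begin{equation}\label{eq:ray}
 \varphi(tx,ty)\ge\varphi(x,y)-(1-t)(x+y)\qquad(0\le t\le1).
\end{equation}
Then $\Phi(\bff)=\sum_\pi\varphi\big(P^{\bff}(\pi,0),P^{\bff}(\pi,1)\big)$ satisfies
$\E\,\Phi(\bff^{(I)})\ge\E\,\Phi(\bff)-O(S/k)$.
\end{lemma}

We apply this to the prover that imitates the simulator, as in \citet{ah}. In an $S$-bit protocol, the divergence between simulated transcripts and that prover's transcripts is determined by $O(S)$ such quantities. It is nearly zero under $\bff$, so it is $O(S^2/k)+o(1)$ on average under $\bff^{(I)}$. Soundness then forces $S=\Omega(\sqrt k)$.

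\section{Conclusion}

Every problem in $\SZK$ can be batched with communication $k^{1/2+\varepsilon}\poly(n)$, and no relativizing method achieves a smaller exponent. Several questions remain. Our protocol protects only against the honest verifier, as did the protocol of \citet{krrsv}, and its prover is unbounded. It would be useful to remove either restriction, where possible, at the same cost. Our lower bound also leaves room for non-relativizing protocols. Excluding these would prove $\SZK\ne\mathsf{BPP}$, since problems in $\mathsf{BPP}$ need no communication at all.

\appendix

\section{Proofs from Section~\ref{sec:method}}

\subsection{Technical lemmas}

\begin{lemma}\label{lem:chain}
Let $\sigma\ge\lambda$ and $K\ge2$. Suppose the minimum of independent copies of $\iota_{D_1},\dots,\iota_{D_\nu}$ is $(\sigma,K)$-concentrated at $\mu$, and let $F$ be the chain of these samplers. Except with probability $3\nu2^{-\lambda}$ over the hash functions, $\iota_F$ is $(8\sigma,K)$-concentrated at $\mu$.
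\end{lemma}

\begin{proof}
Let $h$ denote the hash functions, and let $y=(y_1,\dots,y_\nu)$ be the successive outputs of $D_1^+,\dots,D_\nu^+$ on a uniform input. Averaged over $h$, the $y_j$ are independent with laws $D_j^+$. Thus $M=\min_j\iota_{D_j^+}(y_j)-\lambda\ge0$ has the law of the minimum in the statement.

Let $y'$ come from a second independent input, with the same $h$. By pairwise independence, $y'$ can be coupled to follow an independent copy of $y$ until the two trajectories first meet. Afterwards they agree. Hence
\begin{equation}\label{eq:meet}
 \E\big[F[y_\nu]\,\big|\,y\big]=\P(\text{meet}\mid y)\le\sum_jD_j^+[y_j]\le\nu2^{-M-\lambda}.
\end{equation}
This gives $\E\,2^{M+\lambda-\iota_F}\le\nu$. For the other direction, let $F_j$ be the law of $y_j$ given $h$. Then $F[y_\nu]\ge F_j[y_j]$, so
\[
 \E\,2^{\iota_F-M-\lambda}\le\sum_j\E\big[D_j^+[y_j]/F_j[y_j]\big]\le\nu .
\]
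By Markov's inequality, $\E[2^{|\iota_F-M|}\mid h]\le2^{2\lambda}$ except with probability $2\nu2^{-\lambda}$. Since $\sigma\ge\lambda$, Jensen's inequality then gives $\E[2^{|\iota_F-M|/(2\sigma)}\mid h]\le2$.

Next put $G(y)=2^{|M-\mu|/(2\sigma)}$, so that $\E G^2\le K$. By the coupling, symmetry and \eqref{eq:meet},
\[
 \E[G(y)G(y')]\le(\E G)^2+\E[G(y)^2;\text{meet}]\le(\E G)^2+\nu2^{-\lambda}K .
\]
The left side is the second moment of $\E[G\mid h]$. Chebyshev's inequality shows that $\E[G\mid h]\le2\sqrt K$ except with probability $\nu2^{-\lambda}$. When both bounds hold, Cauchy--Schwarz gives $\E[2^{|\iota_F-\mu|/(4\sigma)}\mid h]\le2K^{1/4}\le K^2$. Jensen's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lem:soft}
Let $K\ge2$ be a power of two, $b=K^4$, and $J=\lceil\log V\rceil$ with $V$ uniform on $[b^2]$. Let $X$ be independent of $J$ and $(\sigma,K)$-concentrated at $\mu$. Let $Y_1,\dots,Y_b$ be independent copies of $X+4\sigma J$.
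\begin{enumerate}
\item[\rm(a)] There is $\mu'$ with $|\mu'-\mu|\le17\sigma\log K$ and $\|\min_jY_j-\mu'\|=O(\sigma)$. The implied constant is absolute.
\item[\rm(b)] Suppose also that $K=2^s$ with $s\ge2$, and that $X=X_1+\dots+X_s$. Each summand may be marked, and the summands with their marks are i.i.d. Assume $\|X_1-\mu/s\|\le\sigma$, that marked summands are at most $\mu/s+\sigma$, and that a mark has probability at least $\delta$, where $\delta\le1/(8s^2)$. Then, with probability at least $s\delta/80$, some $Y_j$ has a marked summand and satisfies
\[
 Y_j\le\mu',\qquad Y_{j'}\ge Y_j+4\sigma\quad\text{for all }j'\ne j .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Assume $\mu=0$. Put $T=4\sigma$, $\Xi=\E\,2^{-X/T}$, $Z=2^{-X/T}/\Xi$ and $\mu'=T\log(b/\Xi)$. Jensen's inequality gives $K^{-1/4}\le\Xi\le K^{1/4}$ and $\E Z^2\le K$, while $\E Z=1$. The bound on $\mu'$ follows. Since $\P(J\le j)=2^j/b^2$ for integers $0\le j\le2\log b$, every real $t$ satisfies
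\begin{equation}\label{eq:count}
 \tfrac12\big(\min\{2^tZ,b\}-1/b\big)\le b\,\P(X+TJ\le\mu'+tT\mid X)\le2^tZ .
\end{equation}

(a) Let $M=\min_jY_j$. A union bound gives $\P(M\le\mu'-tT)\le2^{-t}$. For $1\le2^t\le K$, use $\min\{z,b\}\ge z-z^2/b$ in \eqref{eq:count} to get
\[
 \P(M>\mu'+tT)\le\exp\big(-\tfrac12(2^t-4^tK/b-1/b)\big)\le\exp(-2^t/4).
\]
For $K\le2^t\le b^2$, this tail is at most $e^{-K/4}=O(K^{-8})=O(2^{-t})$. For $2^t>b^2$, use $M\le Y_1$ and $J\le2\log b$. The tail is then at most
\[
 \P\big(X/T>t-\log(b\Xi)\big)\le K^2b^42^{-4t}\le2^{-t}.
\]
So both tails are $O(2^{-t})$ with an absolute constant, which proves (a).

(b) By discarding marks at random, we may assume that a mark has probability exactly $\delta$. Factor $Z=Z_1\cdots Z_s$, where $Z_l=2^{-X_l/T}/\E\,2^{-X_l/T}$. Then $\E Z_l^2\le2$, and $Z_l\ge1/2$ when $X_l$ is marked. Let $Z'=\prod_{l\ge2}Z_l\mathbf 1\{X_l\text{ unmarked}\}$. Cauchy--Schwarz gives $\E Z'\ge(1-\sqrt{2\delta})^{s-1}\ge1/2$, and also $\E Z'^2\le K$.

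Apply \eqref{eq:count} with $t=-2$ on each of the $s$ events that a given summand is the only marked one. As $K\ge4$,
\[
 b\,\P(Y_1\text{ has a mark},\ Y_1\le\mu'-2T)
 \ge\frac{s\delta}2\Big(\E\min\{Z'/8,b\}-\frac1b\Big)
 \ge\frac{s\delta}2\Big(\frac1{16}-\frac K{64b}-\frac1b\Big)\ge\frac{s\delta}{40}.
\]
Independently, all other copies exceed $\mu'-T$ with probability at least $1/2$. The resulting events for $Y_1,\dots,Y_b$ are disjoint, and we add their probabilities.
\end{proof}

\begin{lemma}\label{lem:trim}
Let $D$ be $\sigma$-flat of width $w\le2^\lambda$, where $\sigma\ge\lambda$ is an integer. Put $\nu=\sigma\lambda+1$ and suppose $2\nu\le2^\lambda$. Except with probability $4\nu2^{-\lambda}$, the chain $F$ of $\nu$ copies of $D$ satisfies
\[
 \|\iota_F-H(D)\|\le8\sigma\lambda,\qquad|\supp F|\le2^{H(D)+8\sigma\lambda}.
\]
\end{lemma}

\begin{proof}
The first bound follows from Lemma~\ref{lem:chain} with $K=2\nu$, and \eqref{eq:conc}. For the second, put $\alpha=1/\sigma$ and $\mu=H(D)+\lambda$. Let $N_j$ be the support size after $j$ copies. Averaging over $h_j$ alone,
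\[
 \E N_j\le\sum_y\min\{1,N_{j-1}D^+[y]\}\le N_{j-1}^{1-\alpha}\sum_{y\in\supp D^+}D^+[y]^{1-\alpha}\le2N_{j-1}^{1-\alpha}2^{\alpha\mu}.
\]
So, except with probability $\nu2^{-\lambda}$, every $j\ge2$ satisfies
$\log N_j-\mu\le(1-\alpha)(\log N_{j-1}-\mu)+\lambda+1$.
Starting from $\log N_1-\mu\le w$, we obtain $\log N_\nu-\mu\le1+\sigma(\lambda+1)$, which suffices.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:min}}

Let $K$ be the least power of two with $K\ge r2^s$, and let $\mu=\min_jH(D_j)$. The minimum of the $\iota_{D_j}$ is $(\sigma,K)$-concentrated at $\mu$. By Lemma~\ref{lem:chain}, the chain $F_0$ of $D_1,\dots,D_r$ has $\iota_{F_0}$ that is $(8\sigma,K)$-concentrated at $\mu$.

Take $b,V,J$ as in Lemma~\ref{lem:soft}. Let the sampler $E$ output $V$ together with $32\sigma J$ uniform bits, so that $\iota_E=2\log b+32\sigma J$. Define $F$ as the chain of $b$ copies of $F_0\times E$, with fresh hash functions. Apply Lemma~\ref{lem:soft}(a) at scale $8\sigma$, and then Lemma~\ref{lem:chain} with $K=2$. This gives $\|\iota_F-\mu''\|=O(\sigma)$ for some $\mu''=\mu+O(\sigma\log K)$, with absolute constants. The claims on flatness and entropy follow from \eqref{eq:conc}. The remaining claims are immediate from the construction. \qed

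\subsection{Proof of Proposition~\ref{prop:compress}}

Fix an integer $s\ge160$, depending only on $\varepsilon$. By repeating instances, assume $k$ is a power of two and $k\ge64s^4$. Put $v=\lfloor\log k/(2\log s)\rfloor$, so that $\sqrt k/s<s^v\le\sqrt k$. Call a quantity \emph{small} if it is at most $O_s(1)\cdot(2^vn\lambda)^{O(1)}$, with an absolute exponent. For large enough $s$, every small quantity below is at most $k^\varepsilon\poly(n,\lambda)$. For large enough $c_\varepsilon$, we have $k\le2^{\lambda/2}$, and $\Gamma$, all widths and all chain lengths are at most $2^{\lambda-1}$.

Whenever we apply an operation to all pairs in a family, we use one fresh key for the whole family. Each family has at most $2^{\lambda/2}$ distinct pairs, so a union bound controls the failure probability. We assume below that no such failure occurs.

\paragraph{Step 1: amplifying the gap.}
Let $Q$ be a small quantity, specified in Step 2. Replace each sampler by its $t$-fold product, with $t=(4C^2n\lambda)^2$. By Hoeffding's inequality the samplers are $\sigma$-flat for $\sigma=Cn\sqrt t\ge\lambda$. Their gaps have absolute value at least $\gamma=t\ge4C\sigma$.

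Put $s_0=2C^3$ and replace every sampler $D$ by $\Min(D^{s_0})$, where $D^{s_0}$ is the $s_0$-fold product. By Lemma~\ref{lem:min}, flatness becomes $C\sigma$. Gaps keep their signs and have absolute value at least $s_0\gamma-2Cs_0\sigma\ge C^3\gamma$. We may thus replace $(\sigma,\gamma)$ by $(C\sigma,C^3\gamma)$, which multiplies $\gamma/\sigma^2$ by $C$. Repeat until $\gamma\ge Q\sigma^2$. There are $O(\log(Qn\lambda))$ repetitions, so $\sigma$, $\gamma$, the widths, the circuit sizes and the key lengths remain small.

\paragraph{Step 2: the invariants.}
Set
\[
 \sigma_*=C^{2v+2}\sigma,\qquad e=5Cs\sigma_*,\qquad\Delta=(s+2)e,\qquad\rho=8\sigma_*\lambda .
\]
Every later use of $\Min$ has entropy error at most $e$ and adds at most $e$ to the width. Choose the small quantity $Q$ so that $\gamma\ge Q\sigma^2$ implies
\begin{equation}\label{eq:gamma}
 \gamma\ge\max\{8(v+1)\Delta,\ 40\rho^2\lambda\}.
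\end{equation}
For $i=0,\dots,v$ we build pairs $(A_\ell,B_\ell)$ indexed by labels $\ell\in\{0,1\}^{\lambda/2}$. Write $\tau_i=(3C)^i\tau_0$ and $\delta_i=(s/160)^i/k$. For some real $\mu_i$, stage $i$ will satisfy:
\begin{enumerate}
\item[(I1)] all samplers are $C^{2i+1}\sigma$-flat;
\item[(I2)] $\|H(A_\ell)-\mu_i\|\le\tau_i$ for a uniform label $\ell$;
\item[(I3)] every gap is at least $-e$, and is at most $e$ if all inputs are YES;
\item[(I4)] if some input is NO, at least a $\delta_i$ fraction of labels are \emph{marked}, meaning that their gap is at least $\gamma_i:=\gamma-3(i+1)\Delta$ and $H(A_\ell)\le\mu_i+\tau_i$.
\end{enumerate}
At stage $0$, let $(A,B)$ be the amplified instance numbered $\ell\bmod k$, and use the pair $(\Min(A,B),B)$. Take $\mu_0=0$, and let the integer $\tau_0\ge\gamma$ be a small upper bound on the widths. All four invariants hold.

\paragraph{Step 3: from stage $i$ to stage $i+1$.}
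Put $b=2^{4s}$. Use a fresh hash function to map each new label to $bs$ old labels $\ell_{jl}$ and numbers $V_j\in[b^2]$, for $j\in[b]$ and $l\in[s]$. With $J_j=\lceil\log V_j\rceil$, let
\[
 A^{(j)}=A_{\ell_{j1}}\times\dots\times A_{\ell_{js}}\times U_{4\tau_iJ_j},\qquad A^*=\Min(A^{(1)},\dots,A^{(b)}).
\]
Define $B^{(j)}$ and $B^*$ in the same way, with the same labels and the same $J_j$. The new pair is
\[
 (A',B')=\big(\Min(A^*\times U_\Delta,\,B^*),\ B^*\big).
\]
Lemma~\ref{lem:min} gives (I1). The gap $g^*$ of $(A^*,B^*)$ is at least $-se-2e=-\Delta$, and it is at most $\Delta$ if all inputs are YES. The new gap is within $e$ of $\max\{g^*-\Delta,0\}$, which gives (I3). Writing $Y_j=H(A^{(j)})$ and $M=\min_jY_j$, we also have
\begin{equation}\label{eq:level}
 |H(A')-M|\le\Delta+2e\le\tau_i .
\end{equation}

Suppose first that the $\ell_{jl}$ and $V_j$ are independent and uniform. Lemma~\ref{lem:soft} applies to the $Y_j$ at scale $\tau_i$, with $K=2^s$. It gives a center $\mu_{i+1}$ with $\|M-\mu_{i+1}\|\le C\tau_i$. If some input is NO, part (b) also applies, since $\delta_i\le k^{-1/2}\le1/(8s^2)$. On its event, the minimizing index $j$ has $H(B^{(j)})\ge M+\gamma_i-se$. Every other index has $H(B^{(j')})\ge M+4\tau_i-se$, and $\tau_i\ge\gamma_i$. Hence $g^*\ge\gamma_i-\Delta$, and the new gap is at least $\gamma_{i+1}$. Since $M\le\mu_{i+1}$ on this event, \eqref{eq:level} shows that the new pair is marked.

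The actual new labels give $2^{\lambda/2}$ pairwise independent draws from this distribution. The variable $2^{|M-\mu_{i+1}|/(2C\tau_i)}$ has second moment at most $2$. By Chebyshev's inequality, its average over the new labels is at most $2$, except with probability $6\cdot2^{-\lambda/2}$. With \eqref{eq:level}, this proves (I2). Similarly, the marked fraction is at least $s\delta_i/160$, except with probability $320k\,2^{-\lambda/2}$. This proves (I4).

\paragraph{Step 4: the output.}
At stage $v$, replace $B_\ell$ by $\Min(B_\ell,A_\ell\times U_\gamma)$. All samplers are now $\sigma_*$-flat, and all gaps lie in $[-2e,\gamma+e]$. Put $g=\lfloor\gamma/4\rfloor$. By \eqref{eq:gamma}, gaps are at most $2e\le g$ if all inputs are YES, and marked labels have gap at least $\gamma/2\ge2g$.

Draw $L=\lceil\lambda/\delta_v\rceil$ independent labels. Except with probability $2L2^{-\lambda}$, they all satisfy $|H(A_\ell)-\mu_v|\le\tau_v\lambda$. If some input is NO, one of them is marked except with probability $2^{-\lambda}$. Apply Lemma~\ref{lem:trim} at scale $\sigma_*$ to their samplers, and output the resulting chains. Define the level of each chain as the entropy of the sampler from which it was built. Then (P1)--(P4) hold with $\Gamma=2\tau_v\lambda+2\gamma$, which is small.

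The widths at successive stages satisfy $w_{i+1}\le sw_i+33s\tau_i$. Therefore $w$ is at most $\sqrt k$ times a small quantity. The same holds for $L\le1+\lambda s160^v\sqrt k$, and for the total length of the keys and sampled labels. Each stage makes $O_s(1)$ calls to the preceding one, so the output circuits are built in time $\poly(k,n,\lambda)$. \qed

\section{Proofs from Section~\ref{sec:validity}}

\subsection{Proof of Theorem~\ref{thm:upper}}

Fix coins for which (P1)--(P4) hold. The probability of all other coins is added to each error.

\paragraph{Completeness and simulation.}
Suppose all inputs are YES. By (P2) and (P3), $d_j\ge3\rho\lambda$ for all $j$. Draw $y\sim D_j$ and a uniform $u_j$. The event $\iota_{D_j}(y)\ge\mu_j-\rho\lambda$ fails with probability at most $2^{1-\lambda}$. Conditioned on this event, every atom of $(y,u_j)$ has mass at most $\zeta=2^{1-\mu_j+\rho\lambda-p_j}$.

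For a uniform hash function $h$, the conditional probability that $D_{j-1}(h(y,u_j))=z$ has mean $D_{j-1}[z]$ and variance at most $\zeta D_{j-1}[z]$. By Cauchy--Schwarz, the expected total variation distance from $D_{j-1}$ is at most
\[
 \sqrt{\zeta\,|\supp D_{j-1}|}\le2^{(1+\rho\lambda+\rho-d_j)/2}\le2^{-\lambda}.
\]
The key $\mathrm{Ext}(W,\beta_j)$ is $2^{-\lambda}$-close to uniform. So, on average over $(W,\beta_j)$, step $j$ of \eqref{eq:back} maps $D_j$ to within $\eta=4\cdot2^{-\lambda}$ of $D_{j-1}$.

By downward induction on $j$, the simulated triple $(W,\beta_j,y_{j-1})$ is within $m\eta$ of the product of two uniform laws and $D_{j-1}$. The transcript before challenge $j$ is a function of $(W,y_{j-1})$ and of $(\beta_i,\alpha_i,u_i)_{i<j}$. The latter variables and $\alpha_j$ are independent of the triple. Hence the simulated challenge, given the past, has expected distance at most $2m\eta$ from uniform.

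The prover's conditional laws are the same in the real and simulated transcripts. Summing over challenges, the two transcripts are within $2m^2\eta$. Simulated transcripts are always accepted, so this bounds both errors.

\paragraph{Soundness: one step.}
Write $t_j(y)=\mu_j-\iota_{D_j}(y)$ for $y\in\supp D_j$, and note that $t_j(y)\le w$. Fix $y\in\supp D_{j-1}$ and put $t=t_{j-1}(y)$. A \emph{child} of $y$ is a string $y'\in\supp D_j$ such that $D_{j-1}(h_j(y',u))=y$ for some $u$.

Under a uniform key, a fixed $y'$ is a child with probability at most $2^{p_j+t-\mu_{j-1}}$. By (P1), there are at most $2^{\mu_j+\rho}$ candidates. For any real $t'$, at most $2^{1+\mu_j-t'(1+1/\rho)}$ of them have $t_j(y')\ge t'$. Therefore all but a $2\cdot2^{-\lambda}$ fraction of keys satisfy
\begin{equation}\label{eq:step}
 \#\{\text{children}\}\le2^{\rho+d_j+t+\lambda},\qquad
 t_j(y')\le\frac{t+d_j+\lambda+1}{1+1/\rho}\quad\text{for every child }y' .
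\end{equation}

We now use the extractor as a sampler \citep{zuck}. For fixed $(j,y)$, fewer than $2^{2a}$ strings $W$ make \eqref{eq:step} fail for more than a $3\cdot2^{-\lambda}$ fraction of the $\beta_j$. Otherwise the uniform law on those strings would contradict the extractor property. By a union bound over $(j,y)$, all but an $m2^{-\lambda}$ fraction of master strings work for every $j$ and $y$. Fix such a $W$.

\paragraph{Soundness: the whole interaction.}
Let $y_0^*$ be the prover's first message. The verifier rejects if it lies outside $\supp D_0$. Recursively, let $y_j^*$ be the child of $y_{j-1}^*$ with the announced tag, as long as the children have distinct tags. By induction, the strings computed in \eqref{eq:back} in an accepting execution must be the $y_j^*$. In particular, the verifier rejects if a required child does not exist. Since $y_{j-1}^*$ is determined before challenge $j$, \eqref{eq:step} fails at each step with probability at most $3\cdot2^{-\lambda}$. Suppose that it has not failed so far.

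Within a run we have $d_j=p$, and the recursion in \eqref{eq:step} has fixed point $t_*=\rho(p+\lambda+1)\le4\rho^2\lambda$. Over the $\rho\lambda$ steps of the run, the excess over $t_*$ shrinks by a factor $(1+1/\rho)^{\rho\lambda}\ge2^\lambda\ge w$. Thus every run ends with $t\le t_*+1\le\Gamma$.

The two steps between consecutive runs have $d_j\le3\Gamma$. It follows that $t\le9\Gamma$ from the end of the first run onward, so there are at most $2^{14\Gamma}$ children at each later step. They are determined independently of $\alpha_j$. Two of them share a tag with probability at most $2^{28\Gamma}w2^{-30\Gamma}\le2^{-\lambda}$. Tags within the first run are always distinct.

Finally, take the index $i$ from (P4). The step from $B_i$ to $A_i$ has $d_j\le p-g$, so
\[
 \rho+d_j+t+\lambda\le\rho+3\rho\lambda-g+4\rho^2\lambda+1+\lambda<0 .
\]
There are no children, and the verifier rejects. The failure probabilities sum to at most $5m2^{-\lambda}$.

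\paragraph{Parameters.}
Each error is at most $\poly(k,n,\lambda)2^{-\lambda/2}$. This is at most $2^{-\kappa}$ for some $\lambda=O_\varepsilon(\kappa+\log(kn))$. Besides the coins of Proposition~\ref{prop:compress}, the parties send $O(\rho\lambda w+m\Gamma)$ bits, where $m\le L(\rho\lambda+2)$. The total is $k^{1/2+3\varepsilon}\poly(n,\lambda)$. Replacing $\varepsilon$ by $\varepsilon/4$ absorbs the factors of $\log k$. The samplers are only ever evaluated, so the proof relativizes. \qed

\section{Proofs from Section~\ref{sec:lower}}

\subsection{Proof of Lemma~\ref{lem:split}}

By integrating over thresholds, we may assume that all weights equal one. Call the partial functions \emph{terms}. Let $f_j$ be obtained from a uniform matching with $j$ pairs, by giving independent uniform values to the pairs and to the unmatched points. Let $P_j$ be the probability that $f_j$ satisfies a term.

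Choose two unmatched points $x,x'$ uniformly. Giving them a common value turns $f_j$ into $f_{j+1}$. Condition on $x,x'$ and on all other values. If a term avoiding both points is satisfied, tying them changes nothing. Otherwise, let $\alpha$ be the fraction of values at $x$ that complete a term avoiding $x'$. Define $\alpha'$ symmetrically.

With independent values, some term is satisfied with probability at least $\alpha+\alpha'-\alpha\alpha'$. With a common value, every term containing both points fails, because it is injective. The probability is then at most $\alpha+\alpha'$. So tying gains at most the product $\alpha\alpha'$.

With independent values, $\alpha\alpha'$ is the probability that both points complete such terms. On that event, $\{x,x'\}$ meets every satisfied term, while neither point does so alone. A function that satisfies a term has at most $d^2$ pairs with this property. Indeed, one point must lie in a fixed satisfied term, and the other must lie in a fixed satisfied term that avoids the first. Since $\{x,x'\}$ is uniform among the pairs of unmatched points,
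\[
 P_{j+1}\le P_j\left(1+d^2\Big/\binom{N-2j}2\right).
\]
Put $R=2^{\lfloor n/2\rfloor}$ and $j_*=(N-R)/2$. Multiplying these bounds gives $P_{j_*}\le e^{d^2/R}P_0$.

We can also obtain $f_{j_*}$ from $f_{N/2}$ by dissolving $R/2$ random pairs and redrawing their values. A given satisfied term is untouched with probability at least $1-dR/N$. Hence
\[
 P_0\ge e^{-d^2/R}(1-dR/N)P_{N/2}\ge(1-3d^2/\sqrt N)P_{N/2}.\qquad\qed
\]

\subsection{Proof of Lemma~\ref{lem:stable}}

By \eqref{eq:ray}, $\varphi(x,y)\le x+y$, so $0\le\Phi\le1$. Put $\epsilon=1/k$, $t=k^4$ and $M=t2^{2S+2}$. Draw $M$ independent random tapes for the algorithm, and call its executions on these tapes \emph{trials}. Let $n_m(\pi,b)$ count the outputs equal to $(\pi,b)$ among the first $m$ trials. The tapes are \emph{accurate} for an oracle if
\[
 |n_m(\pi,b)-mP(\pi,b)|\le\epsilon\big(mP(\pi,b)+t\big)\qquad\text{for all }\pi,b\text{ and }m\le M .
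\]
By Bernstein's inequality, each condition fails with probability at most $2e^{-k^2/3}$. So, for any fixed oracle and large $k$, the tapes are accurate except with probability $2^{-3k}$.

\paragraph{Step 1: certificates.}
Fix $\pi$ and $i\in[k]$. A certificate specifies, for each $b\in\{0,1\}$, an integer $m_b\in[M]$ and a set $T_b\subseteq[m_b]$ of at most $t$ trials with output $(\pi,b)$. We require that the queries to $f_i$ made by all trials in $T_0\cup T_1$ together contain no collision. Its value is $\varphi(v_0,v_1)$, where
\[
 v_b=\frac{\max\{|T_b|-\epsilon t,0\}}{(1+\epsilon)m_b}.
\]
Let $G_{\pi,i}\le2$ be the largest value of a certificate. For accurate tapes $v_b\le P(\pi,b)$, and so $\sum_\pi G_{\pi,i}\le\Phi$.

With the tapes and the other functions fixed, $G_{\pi,i}$ has the form required by Lemma~\ref{lem:split}, with $d=2tq\le2N^{1/6}$. Since $3d^2/\sqrt N\le12/k$,
\begin{equation}\label{eq:transfer}
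 \E\,\Phi(\bff^{(i)})\ge(1-12/k)\sum_\pi\E\,G_{\pi,i}(\bff)-2^{-k}.
\end{equation}

\paragraph{Step 2: few trials contain few collisions.}
Under $\bff$, consider a fixed set of $j\le2t$ trials. They make at most $d$ queries. Given the past, each new query is the partner of an earlier one with probability at most $2d/N$. Put $\xi=\lceil2(\log M)/n\rceil+4$. The probability that these trials query both ends of at least $\xi j$ matched pairs, counted over all $k$ functions, is at most
\[
 (2d^2/N)^{\xi j}\le N^{-\xi j/2}\le M^{-j}N^{-2j}.
\]
Take a union bound over the sets of trials. Except with probability $O(1/k)$, the tapes are accurate, all $f_i$ are two-to-one, and every set of $j\le2t$ trials contains at most $\xi j$ collisions. Assume this event from now on.

\paragraph{Step 3: removing collisions.}
Fix $\pi$. For each $b$, take the first $t$ trials with output $(\pi,b)$, and let $m_b$ be the index of the last one. By accuracy these trials exist, and
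$m_b\le(1+\epsilon)t/\big((1-\epsilon)P(\pi,b)\big)$.

The \emph{degree} of a query is the number of these $2t$ trials that make it. For each collision in $f_i$, delete all trials that query its end of smaller degree, breaking ties arbitrarily. What remains is a certificate for $(\pi,i)$. Let $r_i$ be the number of trials deleted.

Let $c_l$ count the collisions, over all functions, whose two ends both have degree at least $l$. Select each of the $2t$ trials independently with probability $1/l$. Each of these collisions is contained in the selection with probability at least $1-2/\mathrm e>1/4$. Step 2 then gives $c_l/4\le2t\xi/l$. Hence
\[
 \sum_ir_i\le\sum_{l=1}^{2t}c_l=O(t\xi\log t)=O(tS),
\]
where we used $\log M=O(S)$ and $\log t\le\min\{n,4S\}$.

Our certificate has $v_b\ge(1-r_i/t-4\epsilon)P(\pi,b)$. By \eqref{eq:ray},
\[
 \frac1k\sum_iG_{\pi,i}(\bff)\ge\varphi\big(P(\pi,0),P(\pi,1)\big)-O(S/k)\big(P(\pi,0)+P(\pi,1)\big).
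\]
Sum over $\pi$, take expectations, and combine with the average of \eqref{eq:transfer} over $i$. \qed

\subsection{Proof of Theorem~\ref{thm:lower}}

Suppose the communication is less than $c\sqrt k$. At a constant-factor cost, and after padding, the parties alternate single bits, the last bit is the verdict, and there are exactly $S=\Theta(c\sqrt k)$ bits.

Modify the verifier so that, with probability $2^{-S}$, it sends only uniform bits. Modify the simulator so that, with the same probability, it outputs a uniform transcript. For large $k$, the simulation error is now at most $\eta=2k^{-2}$, and the other errors are at most $1/3+o(1)$.

Let $Z^{\bff}$ be the law of the simulated transcript. Let $R^{\bff}$ be the law of the transcript when the prover sends uniform bits. Under every oracle, both give each transcript probability at least $4^{-S}$.

\paragraph{The imitating prover.}
Let $\mathcal P$ and $\mathcal V$ be the positions of the prover's and verifier's bits. For a law $Z$ on transcripts, consider the prover that draws each bit from its conditional law under $Z$. Its interaction with the verifier has law
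\[
 \widehat Z(\pi)=2^{|\mathcal P|}R^{\bff}(\pi)\prod_{j\in\mathcal P}Z(\pi_j\mid\pi_{<j}).
\]
The chain rule gives a version of the identity used by \citet{ah} and \citet{gv}:
\begin{equation}\label{eq:KL}
 \mathrm{KL}(Z\|\widehat Z)=-\sum_{j\in\mathcal V}H_Z(\pi_j\mid\pi_{<j})-\E_{\pi\sim Z}\log R^{\bff}(\pi)-|\mathcal P| .
\end{equation}
Write $K(\bff)\in[0,2S]$ for this quantity at $Z=Z^{\bff}$.

\paragraph{YES inputs.}
Expression \eqref{eq:KL} is zero when $Z$ is the law of the honest interaction. Now move $Z$ by at most $\eta$ in total variation. Conditioning on whether an optimal coupling succeeds shows that each conditional entropy changes by at most $\eta+h_2(\eta)\le3\sqrt\eta$, where $h_2$ is binary entropy. The expectation changes by at most $2S\eta$. Thus $K\le5S\sqrt\eta=o(1)$ on YES inputs. Since $2Sk/N=o(1)$, we get $\E K(\bff)=o(1)$. Also, $Z^{\bff}$ accepts with expected probability at least $2/3-o(1)$.

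\paragraph{NO inputs.}
We apply Lemma~\ref{lem:stable} in three ways, each time comparing expectations under $\bff$ and $\bff^{(I)}$.
\begin{itemize}
\item Output $(\pi_{<j},\pi_j)$ from the simulator, and take $\varphi(x,y)=(x+y)h_2(x/(x+y))$. This function is nondecreasing, homogeneous and at most $x+y$. So each conditional entropy in \eqref{eq:KL} falls by at most $O(S/k)$.
\item Toss a fair coin $b$, and draw $\pi$ from $Z^{\bff}$ if $b=0$ and from $R^{\bff}$ if $b=1$. With $\Lambda=2S+1$, take $\varphi(x,y)=x\max\{\Lambda+\log y,0\}/(3\Lambda)$. Condition \eqref{eq:ray} follows from $\log(1/t)\le2(1-t)$ when $t\ge1/2$, and from $\varphi\le x/3$ otherwise. Here $\Phi=(2S+\E_{Z^{\bff}}\log R^{\bff})/(6\Lambda)$. So the expectation in \eqref{eq:KL} falls by at most $O(S^2/k)$.
\item Output only the simulated verdict as $b$, and take $\varphi(x,y)=y$. So the simulator's acceptance probability falls by at most $O(S/k)$.
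\end{itemize}
It follows that $\E K(\bff^{(I)})\le O(S^2/k)+o(1)=O(c^2)+o(1)$. By Pinsker's and Jensen's inequalities, the imitating prover is accepted on $\bff^{(I)}$ with expected probability at least $2/3-O(c)-o(1)$. This input is NO with probability $1-o(1)$, which contradicts soundness when $c$ is small enough. \qed

\subsection{Proof of Corollary~\ref{cor:oracle}}

The oracle supplies, for every $z\in\{0,1\}^n$, a one-to-one or two-to-one function $f_z:[2^n]\to[2^{3n}]$. The language $\{z:f_z\text{ is two-to-one}\}$ reduces to Entropy Difference, so it lies in $\SZK^O$.

Enumerate all triples consisting of a clocked polynomial-time verifier, a clocked polynomial-time simulator and an exponent $j$, listing each triple infinitely often. For the current triple, choose $n$ beyond all lengths fixed so far, and large enough that Theorem~\ref{thm:lower} applies with $k=n^j$. Take $k$ distinct strings of length $n$ as the input. Truncate the verifier so that it rejects before the communication reaches $c\sqrt k$.

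Fix all other functions that the two machines could query and that are not yet defined. By Theorem~\ref{thm:lower}, there is a choice of the $k$ input functions on which the truncated verifier is unsound, or on which no prover meets both the completeness and the simulation requirements. Fix that choice. Later stages do not affect these computations, and any function never assigned is set arbitrarily within the promise.

If the triple belongs to a batch proof with negligible errors, then the truncation must take effect at all but finitely many of its stages. At each such stage the communication is at least $c\sqrt k$. \qed

\end{document}
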